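\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbf K}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lb}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\bs}{\backslash}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\lv}{\mathrm{lv}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
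\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cp}{cp}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\title[Sato-Tate Equidistribution for a Single Discrete Series]{Sato-Tate Equidistribution for a Single Discrete Series: Optimal Weight Exponent and Arbitrary Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Dalal proved equidistribution of local components for automorphic representations with a prescribed discrete series at infinity. There the level is fixed, the distance $m$ from the weight to the walls tends to infinity, and the error is $O(m^{-1})$. We improve this to $O(m^{-c})$ for an explicit $c$, which is optimal in every Dynkin type. For almost simple groups we also save a power of the level, for arbitrary congruence subgroups, and we prove a joint power saving in weight and level for every discrete series, regular or not. For split symplectic and odd orthogonal groups the sharp weight bound holds on the walls too.

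We use the stable trace formula only qualitatively, to show that the error is an exponential polynomial in the weight. An extrapolation argument then turns a weak analytic estimate into the sharp one. No bounds on transfers are needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
This paper strengthens the main theorem of \cite{Dal22}, which concerns families of automorphic representations whose Archimedean component is one prescribed discrete series. We find the best possible exponent in the weight aspect, let the level vary at the same time, and drop the requirement that the weight move away from the walls. The main result is Theorem \ref{mainresult}.

The last two points enlarge the class of families considerably. Scalar-valued Siegel modular forms and quaternionic modular forms have weights that stay on a wall. The level aspect was left open in \cite{Dal22} because the number of contributing endoscopic groups grows with the level.

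The closest earlier work is the following. Shin \cite{Shi12} and Shin and Templier \cite{ST16} treated whole $L$-packets, with the weight and the principal level varying separately. Kim, Wakatsuki and Yamauchi treated holomorphic forms on $\mathrm{GSp}_4$, with explicit secondary terms \cite{KWY20}, and on $\Sp_{2n}$ in the principal level aspect \cite{KWY24}. In \cite[\S3.4]{KWY25} they announce results along a wall for $\Sp_{2n}$, $G_2$ and $F_4$ at fixed level. For Siegel forms of scalar weight $k$ the announced saving is $k^{-n/2+\varepsilon}$. Ours is $k^{-(n-1)}$ for $n\ge2$, although with a less explicit dependence on the Hecke operator. Dalal and Gerbelli-Gauthier \cite{DG22} studied the level aspect for unitary groups.

For fixed Archimedean parameter and arbitrary congruence subgroups, there is the limit multiplicity theorem of Finis and Lapid \cite{FL18b}. It assumes bounds on intertwining operators, which are now known for quasisplit classical groups \cite{GLMS26}. We need no such bounds.

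\subsection{Summary}
\subsubsection{Dalal's work}
Let $G$ be a reductive group over $\Q$ and $\pi_\lb$ a discrete series of $G(\R)$ with Harish-Chandra parameter $\lb$. Write $m(\lb)$ and $\|\lb\|$ for the smallest and the largest of the integers $|\langle\lb,\alpha^\vee\rangle|$, where $\alpha$ runs over the roots.

Consider the discrete automorphic representations with component $\pi_\lb$ and with vectors fixed by an open compact subgroup of level $N$. Test their local components against a Hecke operator of size $Q$, and let $\Err$ be the normalized average minus its Plancherel expectation. Section \ref{families} gives the definitions. In these terms \cite[Thm.~9.1.1]{Dal22} says that, for fixed level and regular weight,
\[
\Err\ll Q^A\,m(\lb)^{-1}.
\]
The varying part of the Hecke operator must be unramified and must avoid an inexplicit finite set of primes.

\subsubsection{The extension}\label{extension}
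Let $\Psi$ run over the Weyl conjugates of the root systems of proper elliptic endoscopic groups and of centralizers of noncentral rational semisimple elements. Put
\[
\eps(\lb)=\max_\Psi\prod_{\alpha>0,\ \alpha\notin\Psi}|\langle\lb,\alpha^\vee\rangle|^{-1}.
\]
Call $G$ \emph{almost simple} if $G_\ad=\Res_{F/\Q}G_0$ with $G_0$ absolutely simple. Then $\eps(\lb)\le m(\lb)^{-c_\wt}$, where $c_\wt$ is given by the table
\[
\begin{array}{c|ccccccccc}
G_0&A_n&B_n&C_n&D_n\ (n\ge4)&E_6&E_7&E_8&F_4&G_2\\ \hline
c_\wt/[F:\Q]&n&n&n&2n-2&16&27&56&8&3
\end{array}
\]
For general $G$, let $c_\wt$ be the minimum over the $\Q$-simple factors. Call $\lb$ \emph{noncompactly regular} if $|\langle\lb,\beta^\vee\rangle|\ge2$ for every noncompact root $\beta$. This includes all regular weights, and scalar Siegel weights $k\ge n+2$.

We prove the following, for Hecke operators that may be ramified and may involve any primes.
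\begin{itemize}
\item For any $G$ and noncompactly regular $\lb$, $\Err\ll Q^A\eps(\lb)$ at fixed level. For almost simple $G$ and arbitrary level,
\[
\Err\ll Q^A\,\eps(\lb)\,N^{-\delta}.
\]
For principal congruence subgroups the level exponent is explicit.
\item For almost simple $G$, every $\lb$ and every level,
\[
\Err\ll Q^A\,(N\|\lb\|)^{-\delta}.
\]
\item For split $\Sp_{2n}$ and $\SO_{2n+1}$ at fixed level, and Hecke operators of that level, $\Err\ll Q^A\eps(\lb)$ for every $\lb$ (Theorem \ref{classical}).
\item No entry of the table can be increased (Proposition \ref{optimal}).
\end{itemize}

The argument has four steps.
\begin{enumerate}
\item Hyperendoscopy shows that the error is an exponential polynomial in $\lb$, up to the contribution of nontempered representations. We control its degrees and frequencies, but not its coefficients.
\item A pre-trace inequality gives upper bounds for the traces of positive Hecke operators, with a small power saving. It also bounds the nontempered contribution.
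\item Godement's formula evaluates the dimension at finitely many integrable weights. By (1) this determines it at all weights. Positivity then turns the upper bounds of (2) into asymptotics.
\item An exponential polynomial with separated frequencies that satisfies a weak bound also satisfies the bound dictated by its degrees.
\end{enumerate}

Several ingredients are borrowed. Hyperendoscopy is due to Ferrari \cite{Fer07} and Dalal; compare also \cite{Pen19}. The growth in $\lb$ of a single endoscopic term is visible in \cite[\S5.2]{Dal22}, and the quasi-polynomial shape of Arthur's formula is familiar from dimension computations such as \cite{Tai17}. Truncated matrix coefficients were used to bound multiplicities in \cite{DW78,Sav89,SX91}. We make that method uniform in $\lb$ by an Agmon-type estimate and a commutator argument in the spirit of \cite{NV21}. The saving for general congruence subgroups rests on \cite{FL18a}, and the count for principal ones is a variant of \cite[\S3]{FLM15}.

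\subsubsection{What remains open}
One expects the bound $\eps(\lb)$ for every $\lb$ and every $G$. When $\lb$ is not noncompactly regular, we prove this only for the groups of Theorem \ref{classical}. For other almost simple groups we obtain only a power saving there. We do not claim that $A$ or the level exponents are optimal.

\subsection{Notational Conventions}
\noindent Groups
\begin{itemize}
\item $G$ is a connected reductive $\Q$-group, not a torus, and $G(\R)$ has discrete series. Other number fields are covered by restriction of scalars.
\item $Z$ is the center, $\mf g=\operatorname{Lie}G_\der$, $d=\dim\mf g$, and $r$ is the $\Q$-rank of $G_\ad$.
\item $[G]=Z(\A)G(\Q)\bs G(\A)$. Haar measures are taken modulo the center, with $\vol[G]=1$.
\item If $G$ is almost simple, $F$ is totally real. We write $h^\vee$ for the dual Coxeter number of $G_0$ and put $c_\lv=[F:\Q](h^\vee-1)$.
\end{itemize}
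\noindent Lie theory
\begin{itemize}
\item $T$ is an elliptic maximal torus of $G_\R$, with roots $\Phi$ and Weyl group $W$.
\item $D_\Psi(\lb)=\prod_{\alpha\in\Psi/\pm1}|\langle\lb,\alpha^\vee\rangle|$ for a subsystem $\Psi\subseteq\Phi$, and $D=D_\Phi$.
\item $\deg\pi$ is the formal degree of $\pi$, taken to be $0$ outside the discrete series.
\end{itemize}
\noindent Automorphic representations and constants
\begin{itemize}
\item $\om$ is a unitary character of $Z(\Q)\bs Z(\A)$, and $R$ is the right regular representation on the space $L^2(\om)$ of automorphic functions with central character $\om$.
\item $\Tr(\pi,h)=\sum_{\Pi_\infty=\pi}m_\disc(\Pi)\tr\Pi^\infty(h)$, summed over the discrete spectrum of $L^2(\om)$.
\item $C$ and $c$ are positive constants that may change from line to line. Unless indicated, they and all implied constants depend only on $G$ and on auxiliary choices made once. They never depend on $\om$.
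\end{itemize}

\section{Trace Formula Background}
\subsection{Discrete Series and the Spectral Side}
Let $G^0=G_\der(\R)^0$. A \emph{parameter} is a Harish-Chandra parameter $\lb$ of $G^0$ whose discrete series is compatible with $\om$. Extending this representation by $\om$ to $Z(\R)G^0$ and inducing gives a discrete series $\pi_\lb$ of $G(\R)$. All discrete series with central character $\om_\infty$ arise this way. The formal degree $\deg\pi_\lb$ is a constant multiple of $D(\lb)$. Positive roots are taken with respect to $\lb$, and the \emph{weight} is $\xi=\lb-\rho$.

Let $e$ be the index of the root lattice in the weight lattice. In a chamber with simple roots $\alpha_1,\dots,\alpha_\ell$, let $\mu_i$ be $e$ times the $i$th fundamental weight. The parameters form a union of \emph{sectors}
\[
\Big\{\lb_0+\sum_in_i\mu_i: n\in\N^\ell\Big\},\qquad 1\le\langle\lb_0,\alpha_i^\vee\rangle\le e,
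\]
where $0\in\N$. Only finitely many sectors occur, even as $\om$ varies.

Let $\varphi_\lb$ be a pseudocoefficient of $\pi_\lb$ \cite{CD90} supported on $Z(\R)G^0$. Let $\eta_\lb$ be the average of the pseudocoefficients over the $L$-packet. Write $I$ for the discrete part of the trace formula with central character $\om$. We recall Salamanca-Riba's theorem \cite{SR99}: an irreducible unitary representation of $G^0$ with regular integral infinitesimal character is a module $A_{\mf q}(\xi)$.

\begin{lem}\label{spectral}
We have
\[
I(\varphi_\lb\otimes h)=\Tr(\pi_\lb,h)+\sum_\pi a(\pi)\Tr(\pi,h).
\]
The sum runs over boundedly many unitary $\pi$ with infinitesimal character $\lb$ that are not discrete series, and $a(\pi)=O(1)$. If $\lb$ is noncompactly regular, all $a(\pi)$ vanish.
\end{lem}

\begin{proof}
The terms of $I$ from proper Levi subgroups have singular infinitesimal character, so they vanish here \cite[\S3]{Art89}. This gives the formula with $a(\pi)=\tr\pi(\varphi_\lb)$.

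Expand $A_{\mf q}(\xi')$ in standard modules. The discrete series that occur are the $A_{\mf b}(\xi')$ for $\theta$-stable Borel subalgebras $\mf b\subseteq\mf q$, each with coefficient $\pm1$ \cite{AJ87}. This bounds $a(\pi)$. If $a(\pi)\ne0$, we may therefore take $\mf q=\mf l\oplus\mf u$ to be standard for the chamber of $\lb$, with $\langle\lb,\alpha^\vee\rangle=1$ for the simple roots of $\mf l$. For noncompactly regular $\lb$ these roots are compact. Then $A_{\mf q}(\xi')$ is a discrete series, a contradiction.
\end{proof}
The last assertion goes back to Williams \cite{Wil85}; compare \cite[Lem.~6.3.1]{Dal22}.

\subsection{Hyperendoscopy and the Simple Trace Formula}
A \emph{path} $\mc H=(H_1,\dots,H_k)$ is a sequence in which $H_i$ is a $z$-extension of a proper elliptic endoscopic group of $H_{i-1}$, and $H_0=G$. We also write $\mc H$ for the last group. It carries a central character on the preimage of $Z(\A)$.

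\begin{thm}[{\cite{Fer07}, \cite[\S\S4.2, 5.1, 5.6]{Dal22}}]\label{hyper}
Fix $h\in C_c^\infty(G(\A^\infty),\om^{-1})$ and a sector. Choose successive transfers $h^{\mc H}$ that are unramified outside a fixed finite set. There is a finite set of paths such that, for all $\lb$ in the sector,
\[
I(\varphi_\lb\otimes h)=I(\eta_\lb\otimes h)+\sum_{\mc H}\sum_{w\in W}c_{\mc H,w}\,I^{\mc H}\big(\eta^{\mc H}_{w\lb+\mu_{\mc H}}\otimes h^{\mc H}\big).
\]
Here $c_{\mc H,w}$ and $\mu_{\mc H}$ do not depend on $\lb$, and $\mu_{\mc H}$ vanishes on the coroots of $\mc H$. Each $\mc H_\R$ has an elliptic maximal torus mapping onto $T$, which identifies its roots with a subsystem of $\Phi$.
\end{thm}

This rests on Arthur's stable trace formula. The remaining cases of the weighted fundamental lemma needed for the latter are treated in \cite{HD26}.

\begin{thm}[{\cite[Thm.~6.1]{Art89}, \cite[\S\S6.4--6.5]{Dal22}}]\label{simple}
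For $\mc H$ as above, or for $\mc H=G$,
\[
I^{\mc H}(\eta_{\lb'}\otimes h')=\sum_M\sum_\gamma a(M,\gamma)\,\Theta_M(\gamma,\lb')\,O^M_\gamma(h'_M).
\]
Here $M$ runs over the standard rational Levi subgroups for which the quotient of split centers $A_M/A_{\mc H}$ has the same dimension over $\Q$ and over $\R$. The element $\gamma$ runs over the $\R$-elliptic semisimple classes of $M(\Q)$ modulo the central subgroup. Only finitely many of the orbital integrals of the constant terms $h'_M$ are nonzero, and $a(M,\gamma)$ does not depend on $\lb'$. Up to a sign depending only on $G$, the number $a(G,\gamma)$ has sign $(-1)^{q(G_\gamma^0)}$, where $q$ is half the dimension of the symmetric space.
\end{thm}

The function $\Theta_M$ is Arthur's $\Phi_M$. In particular $\Theta_G(\gamma,\lb)=\tr\xi(\gamma^{-1})$, where $\xi$ also denotes the representation of highest weight $\xi$. In general, $\Theta_M(\gamma,\lb')$ is a linear combination of the traces of $\gamma^{-1}$ on the representations of $M$ with highest weights $w\lb'-\rho$. The coefficients depend only on $\gamma$ and the chamber of $\lb'$; see \cite[\S4]{Art89} and \cite[\S5]{GKM97}.

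If $M_\gamma^0$ has roots $\Psi$, Weyl's formula evaluates the trace of $\gamma$ in highest weight $\lb'-\rho$ as
\begin{equation}\label{weyl}
\sum_w\sgn(w)\,\frac{D_\Psi(w\lb')}{D_\Psi(\rho_\Psi)}\,\frac{\gamma^{w\lb'-\rho}}{\prod_{\alpha\in\Phi_M^+\setminus\Psi}(1-\gamma^{-\alpha})}.
\end{equation}
The sum is over the $w\in W_M$ for which $w\lb'$ is dominant for $\Psi$.

\section{Trace Formula Computation Set-Up}
\subsection{Defining Families}\label{families}
Fix a faithful rational representation of $G$ with $\mf g$ as a summand, and a lattice compatible with this decomposition. In the almost simple case, take the lattice in $\mf g$ to be an $\mc O_F$-module. Let $\K\subset G(\A^\infty)$ be the stabilizer of the lattice and $\K(N)$ its principal congruence subgroups. Let $\K(N)^+$ be the intersection of $\K(N)$ with the image of $G_{\rm sc}(\A^\infty)$.

\begin{dfn}
Let $Q\ge1$ be an integer and $S$ the set of its prime divisors. Let $U\subseteq\K^S$ be an open subgroup such that $\om$ is trivial on $U\cap Z(\A)$. Its \emph{level} is the least $N$ with $\K^S(N)^+\subseteq U$.

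A \emph{test function of size $Q$ and level $N$} is a function $h=h_S\otimes\mathbf 1_{U,\om}$ in $C_c^\infty(G(\A^\infty),\om^{-1})$ such that:
\begin{itemize}
\item $\mathbf 1_{U,\om}$ equals $1$ on $U$ and vanishes outside $Z(\A^{S,\infty})U$;
\item $|h_S|\le1$, and $h_S$ is bi-invariant under $\K_S(Q)$;
\item $Q\Ad(g^{\pm1})$ is integral for $g$ in the support of $h_S$.
\end{itemize}
It is \emph{principal} if $U=\K^S(N)$.
\end{dfn}

The family $\mc F=\mc F(\om,\lb,U)$ consists of the $\Pi$ with $\Pi_\infty=\pi_\lb$, weighted by $a_{\mc F}(\Pi)=m_\disc(\Pi)\dim(\Pi^{S,\infty})^U$. Let $\bar U$ be the image of $U$ modulo the center. The normalized empirical measure is
\[
\mu_{\mc F}(\widehat h_S)=\frac{\vol\bar U}{\deg\pi_\lb}\sum_\Pi a_{\mc F}(\Pi)\tr\Pi_S(h_S)=\frac{\Tr(\pi_\lb,h)}{\deg\pi_\lb}.
\]
Plancherel measure with central character $\om_S$ satisfies $\mu^{\rm pl}_{\om}(\widehat h_S)=h(1)$. We put
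\[
\Err(\lb,h)=\mu_{\mc F}(\widehat h_S)-\mu^{\rm pl}_\om(\widehat h_S),\qquad
E_h(\lb)=I(\varphi_\lb\otimes h)-h(1)\deg\pi_\lb.
\]

\begin{note}
Dalal fixes the central character only on a subgroup of $Z(\A)$. After a twist, a family of \cite{Dal22} is a union of boundedly many of ours, and its main term is the sum of ours. The test functions there have size $Q\ll q_{S_1}^{1+C\kappa}$.
\end{note}

Let $U_h=\K_S(Q)U$ and $e_h=\mathbf 1_{U_h,\om}$. This is a test function of size $1$ and of level between $N$ and $NQ$. Counting cosets gives $\|h\|_1\le(2Q)^C\|e_h\|_1$. Hence
\begin{equation}\label{domination}
|\Tr(\pi,h)|\le(2Q)^C\Tr(\pi,e_h).
\end{equation}
For the same reason, if $h=h^*$ then $(2Q)^Ce_h\pm h$ is \emph{positive}, meaning that it acts by a positive semidefinite operator in every unitary representation.

\subsection{The Expected Error}
Let $\mc S$ be the set of subsystems $\Psi$ described in Section \ref{extension}, so that $\eps(\lb)D(\lb)=\max_{\Psi\in\mc S}D_\Psi(\lb)$. A proper rational Levi subgroup is the centralizer of a rational element, so its root system belongs to $\mc S$.

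\begin{lem}\label{epsbound}
We have $\eps(\lb)\le m(\lb)^{-c_\wt}$. If $G$ is almost simple, then also $\eps(\lb)\ll\|\lb\|^{-1}$.
\end{lem}

\begin{proof}
Let $\Psi\in\mc S$. By Galois symmetry, $\Psi$ is proper in every irreducible component of the root system of some $\Q$-simple factor. Either $\Psi$ is closed in $\Phi$, or $\Psi^\vee$ is closed in $\Phi^\vee$. By the Borel--de Siebenthal classification, the largest such proper subsystems are, in the order of the table,
\begin{equation}\label{largest}
A_{n-1},\quad D_n,\quad D_n,\quad D_{n-1},\quad D_5,\quad E_6,\quad E_7\times A_1,\quad B_4\text{ or }C_4,\quad A_2.
\end{equation}
Counting roots gives the first bound.

The span of $\Phi\setminus\Psi$ is stable under the reflections in $\Psi$ and under those in $\Phi\setminus\Psi$. For almost simple $G$ it meets every component, so it is the whole space. Thus some $\alpha\notin\Psi$ has $|\langle\lb,\alpha^\vee\rangle|\gg\|\lb\|$.
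\end{proof}

\section{The Geometric Side as a Function of the Weight}
\subsection{Exponential Polynomials}
Write $\cp(g)=\det(x-\Ad g)$ for the characteristic polynomial on $\mf g$.

\begin{prop}\label{structure}
Let $h$ be a test function of size $Q$ and level $N$. On each sector, $E_h(\lb)$ is a finite linear combination of functions $D_\Psi(\lb)\,t^{\lb-\lb_0}$. Here $\Psi$ is contained in a member of $\mc S$, and $t\in T_\ad(\C)$ satisfies:
\begin{enumerate}
\item $\cp(t)\in Q^{-d}\Z[x]$;
\item $|\alpha(t)|\le Q^C$ for all $\alpha\in\Phi$;
\item $\cp(t)-(x-1)^d\in NQ^{-d}\Z[x]$ if $h$ is principal.
\end{enumerate}
\end{prop}

\begin{proof}
For each path there is a $\Q$-morphism from the variety of semisimple classes of $\mc H$ to that of $G$. Through it, $\cp$ becomes an invariant polynomial map on $\mc H$, defined over $\Q$.

On the support of $h$, the map $\cp$ takes values in the compact open set of adelic polynomials cut out by (1), and by (3) when $h$ is principal. At each step of a path, multiply the transfer by the indicator function of the preimage of this set. This does not change its stable orbital integrals. So we may assume that every $h^{\mc H}$ has the same support property.

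Now insert Theorem \ref{simple} into Theorem \ref{hyper}. The term with $\mc H=M=G$ and $\gamma$ central is $\eta_\lb(1)h(1)=h(1)\deg\pi_\lb$. By \eqref{weyl}, every other term is a combination of functions $D_\Psi(\lb)t^{\lb-\lb_0}$. In these, $\Psi$ is conjugate to the root system of $M_\gamma^0$, and $t$ is conjugate to the image of $\gamma^{-1}$. If $\mc H\ne G$, this root system lies in that of $H_1$. Otherwise it lies in that of a proper Levi subgroup or of a noncentral centralizer.

If the term is nonzero, the support property gives (1) and (3). Here we use that $\cp(\gamma)=\cp(\gamma^{-1})$ has rational coefficients, and that $\cp$ is constant on cosets of the unipotent radical in a parabolic subgroup.

It remains to prove (2). Since $\gamma$ is $\R$-elliptic in $M$, we have $|\alpha(\gamma)|=e^{\alpha(X)}$ for all $\alpha\in\Phi$, with $X$ in the Lie algebra of the real split center of $M$. The roots of $G$ are trivial on the real split center of $\mc H$. By the condition on $M$, we may therefore take $X$ in $\operatorname{Lie}A_M(\R)$, for the $\Q$-split center $A_M$, and in the span of the coroots of $\mc H$.

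Choose a rational parabolic subgroup $P$ of $\mc H$ with Levi factor $M$ for which $X$ is dominant. The nonzero rational number $\det(\Ad\gamma^{-1}|\mf n_P)$ is a product of roots of $\cp(\gamma)$, so its denominator divides $Q^{d^2}$. Hence $2\rho_P(X)\le d^2\log Q$. This bounds $|\beta(X)|$ for every root $\beta$ of $\mc H$. As $\Phi$ has finitely many subsystems, $|\alpha(X)|\le C\log Q$ for all $\alpha\in\Phi$.
\end{proof}

\subsection{Extrapolation}
We use multi-index notation in the next lemma. Its constants depend only on $k$ and $\ell$.

\begin{lem}\label{interp}
Let $B\ge2$ be an integer and $\Xi$ a set of at most $B$ complex numbers, at mutual distances at least $1/B$. Assume that each $z\in\Xi$ has $|z|=1$ or $1/B\le|z|\le1-1/B$. Let $\mc M\subseteq\{0,\dots,k\}^\ell$ be closed under decreasing a coordinate.

Let $f$ be a linear combination of the functions $n^az^n$ with $a\in\mc M$ and $z\in\Xi^\ell$. If $|f(n)|\le\prod_i(1+n_i)^k$ on $\N^\ell$, then
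\[
|f(n)|\ll B^C\max_{a\in\mc M}\prod_i(1+n_i)^{a_i}.
\]
\end{lem}

\begin{proof}
First let $\ell=1$ and $f(n)=\sum_zp_z(n)z^n$ with $\deg p_z\le k$. Write $f=f_1+f_2$, where $f_1$ collects the terms with $|z|=1$.

Recover the coefficients of $f$ from its first $(k+1)|\Xi|$ values. The determinant is a confluent Vandermonde determinant. It is a nonzero integer times a product of $O(B^2)$ factors $z$ or $z-z'$. By Cramer's rule, all coefficients are at most $\exp(CB^3)$. Hence $|f_2(n)|\le1$ for $n\ge L=C_1B^5$, where $C_1$ is a large integer.

Let $\|p\|$ be the supremum norm on $[L,2L]$. Partial summation bounds each cross term of $\sum|f_1(n)|^2$ by $O(B\|p_z\|\|p_{z'}\|)$, so
\[
L^{2k+1}\gg\sum_{L\le n<2L}|f_1(n)|^2\ge(cL-CB^2)\sum_{|z|=1}\|p_z\|^2.
\]
Thus the coefficients of $f_1$ are $O(B^C)$. It follows that $f_2=f-f_1$ is $O(B^C)$ for $n\le L$, and therefore for all $n$.

For $a\ge1$, let $\mathsf P_af$ be the sum of the terms of $f$ of the form $n^az^n$ with $|z|=1$. Put $\mathsf P_0=1-\sum_{a\ge1}\mathsf P_a$. We have shown that $|\mathsf P_af(n)|\ll B^C(1+n)^a$ for every $a$.

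For general $\ell$, apply these operators in one variable at a time. This writes $f$ as a sum of functions $(\mathsf P_{a_1}\otimes\dots\otimes\mathsf P_{a_\ell})f$, each $O(B^C\prod_i(1+n_i)^{a_i})$. Such a function vanishes unless $a$ lies below an element of $\mc M$, in which case $a\in\mc M$.
\end{proof}

\begin{prop}\label{extrapolate}
Let $h$ be a test function of size $Q$ and level $N$, and fix a sector.
\begin{enumerate}[(a)]
\item If $|E_h(\lb)|\le b\|\lb\|^d$ on the sector, then $E_h(\lb)\ll b\,Q^C\eps(\lb)D(\lb)$ there.
\item Suppose that $Q=1$, or that $h$ is principal and $N\ge(2Q)^C$. For each $m_0$ there is a finite subset $\Sigma$ of the sector, independent of $h$, on which $m\ge m_0$ and for which
\[
E_h(\lb)\ll_{m_0}\eps(\lb)D(\lb)\max_{\Sigma}|E_h|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In the coordinates $n$, each factor of $D_\Psi$ has nonnegative integer coefficients and positive constant term. Let $\mc M$ be the set of exponents occurring in the $D_\Psi$ for $\Psi\in\mc S$. It is closed under decreasing a coordinate, and $\prod_i(1+n_i)^{a_i}\le\eps(\lb)D(\lb)$ for $a\in\mc M$.

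The frequencies of $E_h$ in the $i$th variable are numbers $z=t^{\mu_i}$. By Proposition \ref{structure}, both $z$ and $z^{-1}$ are algebraic of bounded degree, with denominator dividing a fixed power of $Q$ and all conjugates at most $Q^C$. There are at most $(2Q)^C$ such numbers. Taking norms shows that $z-z'$ and $z\bar z-1$ are either zero or at least $(2Q)^{-C}$ in absolute value. Under the hypothesis of (a), the terms with some $|z|>1$ cancel. Lemma \ref{interp} now gives (a).

In (b), if $Q=1$ then $t$ has bounded order by Kronecker's theorem. In the other case, properties (2) and (3) force $\cp(t)=(x-1)^d$, so $t=1$. Thus $E_h$ lies in a fixed finite-dimensional space of quasi-polynomials, all of which are $O(\eps D)$. A quasi-polynomial that vanishes wherever $m\ge m_0$ is zero. So the values at finitely many such points define a norm on this space.
\end{proof}

\section{Lemmas on Siegel Sets}
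\subsection{Counting Rational Points}
Fix a minimal rational parabolic subgroup $P_0$ and a maximal split torus $A_0$ of $P_0\cap G_\der$. Let $\Delta_0$ be the simple roots, $\delta_0$ the modulus character, and $H:G(\A)\to\mf a_0$ the Iwasawa height. Let $A^+$ be the set of $a\in A_0(\R)^0$ with $\alpha(a)\ge1$ for all $\alpha\in\Delta_0$.

Let $\mf S\subseteq P_0(\Q)Z(\A)\bs G(\A)$ be defined by $\alpha(H(x))\ge-C$ for all $\alpha\in\Delta_0$. By reduction theory it maps onto $[G]$ with bounded fibers. Each $x\in\mf S$ has a representative $ay$ with $a\in A^+$, with $\log a=H(x)+O(1)$, and with $y$ in a fixed compact set $\Omega$.

For $Y\ge2$, let $[G]_Y$ be the image of the part of $\mf S$ where all $\alpha(H(x))\le\log Y$. Its complement has volume $O(Y^{-c})$. The integral of $\delta_0(e^{H(x)})$ over that part of $\mf S$ is $O(\log^rY)$. Averaging over right translates by a fixed neighborhood of $1$ changes $H$ by $O(1)$. So, after enlarging $\Omega$, every measurable $\phi\ge0$ on $[G]$ satisfies
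\begin{equation}\label{siegel}
\int_{[G]_Y}\phi\ll\log^rY\,\sup_{a\in A^+}\delta_0(a)^{-1}\int_\Omega\phi(ay)\,dy.
\end{equation}
We take $\Omega=\Omega_\infty\times\bigcup_jy_j\K$, with finitely many $y_j$.

For almost simple $G$, write elements of $G_\ad(\Q)$ as matrices in an $F$-basis of $\mf g$ consisting of $A_0$-weight vectors. The simple ideals $\mf g_\sigma$ of $\mf g_\R$ are indexed by the real places $\sigma$ of $F$. Write $g_\sigma$ for the restriction of $\Ad g$ to $\mf g_\sigma$.

\begin{lem}\label{count}
Let $G$ be almost simple and $a\in A^+$. Let $B\ge2$ be an integer, $\mf d\subseteq\mc O_F$ a nonzero ideal, and $0<\theta\le1$. Put $L=\Nm(\mf d)/\theta$. Consider the $\gamma\in G_\ad(\Q)\setminus\{1\}$ such that $B(\gamma-1)$ has entries in $\mf d$ and
\[
\|a^{-1}\gamma a-1\|\le B,\qquad\|(a^{-1}\gamma a)_\sigma-1\|\le\theta B.
\]
Their number is $O(B^C\delta_0(a)L^{1-h^\vee})$. With $\mf d=(1)$ and $\theta=1$, the bound holds for every $G$, using a $\Q$-basis.
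\end{lem}

\begin{proof}
Let $P=MN_P$ be the intersection of the maximal standard parabolics $P_\alpha$ for which $\alpha(a)>B^{C_1}$, where $C_1$ is large. We first show that $\gamma\in P$.

The group $P_\alpha$ is the stabilizer of the highest weight line $\Q v=\bigwedge^{\rm top}\mf n_{P_\alpha}$. In the representation generated by $v$, every other weight is lower by $\alpha$ plus a nonnegative combination of simple roots. The corresponding coordinates of $\gamma v$ are therefore $O(B^C/\alpha(a))$. They have denominators $O(B^C)$, so they vanish.

Write $\gamma=m\exp X$ with $m\in M(\Q)$ and $X\in\mf n_P(\Q)$. The matrix $m$ is the block diagonal part of $\gamma$ for the $A_M$-weights. The simple roots of $M$ are at most $B^{C_1}$ on $a$. Hence $B(m-1)$ has entries in $\mf d$ that are $O(B^C)$ at all places and $O(\theta B^C)$ at $\sigma$. So there are $O(B^C)$ choices for $m$.

A coordinate of $X$ of weight $\beta$ is $O(B^C\beta(a))$, with a fixed denominator $O(B^C)$. The total count is thus $O(B^C\delta_0(a))$. This uses no simplicity, and it proves the lemma unless $L>B^{C_2}$ for a large $C_2$.

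In that remaining case, taking norms shows that $m=1$. Then $X=\log\gamma\ne0$, and its coordinates inherit the congruence modulo $\mf d$ and the factor $\theta$ at $\sigma$. A box centered at $0$ of volume $V$ contains $O(V/\Nm\mf d)$ nonzero elements of $\mf d$, since differences of distinct elements have norm at least $\Nm\mf d$.

For a positive absolute root $\beta$ of $G_0$, put $b_\beta=\beta(a)^{[F:\Q]}\ge1$. The number of $X$ is
\[
\ll B^C\prod_\beta\max(1,b_\beta/L)=B^C\delta_0(a)\prod_\beta\min(b_\beta,L)^{-1}.
\]
It is zero unless the highest root $\tilde\beta$ has $b_{\tilde\beta}\gg LB^{-C}$. There are $h^\vee-2$ disjoint pairs of positive roots with sum $\tilde\beta$. Each pair, and $\tilde\beta$ itself, contributes at least $\min(b_{\tilde\beta},L)$ to $\prod_\beta\min(b_\beta,L)$.
\end{proof}

\subsection{Bounds on Noncentral Terms}
We need the following result of Finis and Lapid.

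\begin{thm}[{\cite[Thm.~5.3, Cor.~5.8]{FL18a}}]\label{FL}
Let $G$ be almost simple. There are $c_1,c_2>0$ such that, for every open $U\subseteq\K$ of level $\prod p^{n_p}$ and every $x\in\K$,
\[
\vol\{k\in\K:k^{-1}xk\in U\}\ll\Big(\sideset{}{'}\prod_pp^{n_p}\Big)^{-c_1}.
\]
The product omits those $p$ for which $\Ad x\equiv1$ modulo $p^{\lceil c_2n_p\rceil}$ on some nonzero ideal of $\mf g\otimes\Q_p$.
\end{thm}

For $f\ge0$ on $G(\R)/Z(\R)$, put
\[
J_Y(f,h)=\int_{[G]_Y}\sum_{1\ne\gamma\in G(\Q)/Z(\Q)}(f\otimes|h|)(x^{-1}\gamma x)\,dx.
\]

\begin{lem}\label{offdiag}
Let $h$ have size $Q$ and level $N$. Suppose that $0\le f\le1$ and that $f(g)=0$ for $\|\Ad g\|>X$, where $X\ge2$. Then
\[
J_Y(f,h)\ll b\,(QX)^C\log^rY
\]
with $b=1$. If $G$ is almost simple, we may also take:
\begin{enumerate}
\item $b=N^{-c}$;
\item $b=N^{-c_\lv}$, if $h$ is principal;
\item $b=\theta^c$, if some unit vector $u$ in some $\mf g_\sigma$ satisfies $f(g)\,|\Ad(g)u-u|\le\theta$ for all $g$.
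\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{siegel}, we must bound
\[
\delta_0(a)^{-1}\sum_{\gamma\ne1}\int_{\Omega_\infty}f(y^{-1}a^{-1}\gamma ay)\,dy\int_\K|h|(k^{-1}y_j^{-1}\gamma y_jk)\,dk.
\]
Apply Lemma \ref{count} with $B$ a fixed multiple of $Q\lceil X\rceil$. Taking $\mf d=(1)$ gives $b=1$, and taking $\mf d=(N)$ gives (2).

For (1), let $U'=(Z(\A)\cap\K^S)U$ have level $N'$. The commutators of $U'$ lie in $U$. Since $G_{\rm sc}$ is semisimple and simply connected, the closed commutator subgroup of $\K^S(N')^+$ contains $\K^S(CN'^2)^+$. Hence $N^{1/2}\ll N'\le N$.

Apply Theorem \ref{FL} to $\K_SU'$, and distinguish whether the omitted prime powers have product less than $N'^{1/2}$. If they do, the integral over $\K$ is $O(N^{-c})$. If not, $B(\gamma-1)$ has entries in an ideal $\mf d\mid N'$ with $\Nm\mf d\gg N^c$. There are $N^{o(1)}$ such ideals, so Lemma \ref{count} gives (1).

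For (3), we may assume $\theta\le1$. Consider the maps $y\mapsto\mathsf T\Ad(y)u$, with $\mathsf T\in\operatorname{End}\mf g_\sigma$ and $\|\mathsf T\|=|u|=1$. They form a compact set in a finite-dimensional space of analytic maps. None vanishes on a component of $G(\R)$, because $\mf g_\sigma$ is simple. By the sublevel estimate \cite[Prop.~3.4]{KM98}, the subset of $\Omega_\infty$ where such a map has norm at most $s$ has measure $O(s^c)$.

So the integral over $\Omega_\infty$ is $O(\theta^c)$ when $\|(a^{-1}\gamma a)_\sigma-1\|\ge\theta^{1/2}$. By Lemma \ref{count}, the other $\gamma$ number $O(B^C\delta_0(a)\theta^{1/2})$.
\end{proof}

\subsection{Mass in the Cusps}
The next lemma covers residual as well as cuspidal forms.

\begin{lem}\label{tight}
Let $\phi\in L^2(\om)$ be an automorphic form with integral infinitesimal character $\lb$ that is fixed by $\K(N)^+$. Suppose that $\|R(X)\phi\|\le B|X|\|\phi\|$ for $X\in\mf g_\R$, where $B\ge1$. Then
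\[
\int_{[G]\setminus[G]_Y}|\phi|^2\ll(NB)^CY^{-c}\|\phi\|^2,
\]
uniformly in $\lb$.
\end{lem}

\begin{proof}
Fix $\alpha\in\Delta_0$ and let $P=P_\alpha$. It suffices to integrate over the set $\mf S_\alpha\subset\mf S$ where $\alpha(H(x))>\log Y$. Let $\phi_P$ be the constant term.

For $x=ay\in\mf S_\alpha$, the function $u\mapsto\phi(ux)$ on $N_P(\Q)\bs N_P(\A)$ descends to a connected cover, of degree $O(N^C)$, of a fixed compact nilmanifold. The Poincar\'e constant of this cover is $O(N^C)$. Also $\Ad(x_\infty^{-1})$ has norm $O(Y^{-1})$ on $\mf n_P$. Therefore
\[
\int_{\mf S_\alpha}|\phi-\phi_P|^2\ll N^CY^{-2}B^2\|\phi\|^2.
\]

Let $\varpi^\vee$ be the fundamental coweight for $\alpha$. Put $a_t=\exp(t\varpi^\vee)$ and $f_x(t)=\delta_P(a_t)^{-1/2}\phi_P(a_tx)$. Let $\mf S(j)$ be the part of $\mf S$ where $j\le\alpha(H(x))<j+1$. For $j\ge0$,
\[
\int_{\mf S(j)}|\phi_P|^2=\int_{\mf S(0)}|f_x(j)|^2\,dx,
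\]
and the sum over $j$ is $O(\|\phi\|^2)$.

By the Harish-Chandra homomorphism, $f_x$ is killed by $\prod_{w\in W}(\partial_t-\langle w\lb,\varpi^\vee\rangle)$. These exponents lie in a fixed discrete subgroup of $\R$. For almost every $x$, square summability leaves only the negative ones. So $f_x(j)$ satisfies a linear recurrence of order $|W|$ with characteristic roots in $[0,e^{-c}]$.

The companion matrices of such recurrences form a compact set. Hence $|f_x(j)|\ll e^{-cj}\max_{0\le i<|W|}|f_x(i)|$ uniformly, for a smaller $c$. Summing over $j>\log Y-1$ finishes the proof.
\end{proof}

\section{Upper Bounds on the Spectral Side}
\subsection{An Archimedean Test Function}

\begin{prop}\label{arch}
Let $\pi$ be an irreducible unitary representation of $G^0$ with regular integral infinitesimal character $\lb$. It has a $K$-finite unit vector $v$, with $\|\pi(X)v\|\ll\|\lb\||X|$, for which the following holds. For each $s\ge1$ there is a continuous function $f=f_0*f_0^*$, supported where $\|\Ad g\|\le e^{Cs}$, such that:
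\begin{enumerate}
\item $\pi(f)v=v$;
\item $f(1)\le\deg\pi+O(e^{-cs}D(\lb))$;
\item $|f(g)|\,|\Ad(g)u-u|\ll e^{Cs}\|\lb\|^{-1/2}f(1)$ for all $g$, for some unit vector $u$ in a simple ideal of $\mf g_\R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mf g_\R=\mf k\oplus\mf p$ be the Cartan decomposition determined by $T$, and $K\subseteq G^0$ the maximal compact subgroup. Write $\pi=A_{\mf q}(\xi)$. After replacing $\lb$ by a Weyl conjugate, $\mf q=\mf l\oplus\mf u$ is standard and $\lb=\xi+\rho$. The $K$-type $\tau$ of highest weight $\Lambda=\xi+2\rho(\mf u\cap\mf p)$ occurs once in $\pi$ \cite{VZ84}. Let $v$ be a unit highest weight vector in it, and put $\psi(g)=\langle\pi(g)v,v\rangle$.

\underline{Behavior near the identity:} Normalize root vectors so that $E_\alpha$ and $E_{-\alpha}$ are dual under the Killing form. Arrange that $\pi(E_\alpha)^*=\pm\pi(E_{-\alpha})$, with the plus sign for compact $\alpha$. For compact $\alpha>0$ we have $E_\alpha v=0$ and $\|E_{-\alpha}v\|^2=(\Lambda,\alpha)$. For noncompact $\beta>0$ we have $\|E_\beta v\|^2=\|E_{-\beta}v\|^2+(\Lambda,\beta)$.

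Split $\rho=\rho_c+\rho_n$ into its compact and noncompact parts. Evaluating the Casimir operator on $v$ gives
\[
2\sum_\beta\|E_{-\beta}v\|^2=(\Lambda,\Lambda+2\rho_c-2\rho_n)-(\xi,\xi+2\rho).
\]
The terms involving $\xi$ add up to $4(\xi,\rho(\mf u\cap\mf p)-\rho_n)$. This is zero because $\xi$ is orthogonal to the roots of $\mf l$. So the right side is $O(1)$, and
\begin{equation}\label{rootbound}
\|E_\alpha v\|^2\ll|\langle\lb,\alpha^\vee\rangle|\qquad\text{for all }\alpha\in\Phi.
\end{equation}

Let $X$ be a sum of components in the real root planes, of sizes at most $c\langle\lb,\alpha^\vee\rangle^{-1/2}$. Then $\|\pi(e^X)v-v\|\le1/2$, so $|\psi(e^Xt)|\ge1/2$ for $t\in T(\R)\cap G^0$. Let $\varrho(g)$ be the distance from $K$ to $gK$, and put $\mc I(s)=\int_{\varrho\le s}|\psi|^2$. We conclude that
\begin{equation}\label{localmass}
\mc I(1)\gg D(\lb)^{-1}.
\end{equation}

\underline{A uniform spectral gap:} Let $X_i$ be an orthonormal basis of $\mf p$, and put $b=\sum\|\pi(X_i)v\|^2\ll\|\lb\|$. Let $L$ be the left regular representation. Consider the form
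\[
\mc Q(\phi)=\sum_i\|L(X_i)\phi\|^2-b\|\phi\|^2
\]
on square-integrable functions that transform under $K\times K$ as $\psi$ does. In the Plancherel decomposition only representations $\pi'$ containing $\tau$ occur. On such a $\pi'$, the form is multiplication by the difference $\kappa(\pi')$ of the Casimir eigenvalues of $\pi$ and $\pi'$.

Since $\tau$ occurs in $\bigwedge^*\mf p\otimes\xi$, Kuga's lemma \cite[II.2--3]{BW00} gives $\kappa(\pi')\ge0$ for every irreducible unitary $\pi'$ containing $\tau$. If equality holds, $\pi'$ has nonzero cohomology and hence infinitesimal character $\lb$. An irreducible unitary representation with this infinitesimal character that contains $\tau$ is $\pi$ \cite[Prop.~6.1]{VZ84}.

The Plancherel measure is carried by representations induced from a discrete series $\sigma$ and a unitary character $e^{i\nu}$. For these, $\kappa=(\lb,\lb)-(\lb_\sigma,\lb_\sigma)+(\nu,\nu)$. The $K$-types do not depend on $\nu$, and the value of $\kappa$ at $\nu=0$ lies in a fixed discrete subgroup of $\R$. If the parabolic is proper, the infinitesimal character at $\nu=0$ is singular, so this value is positive.

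Hence $\kappa\ge c$, except when $\pi'=\pi$ is a discrete series. Thus $\mc Q(\phi)\ge c\|\phi\|^2$ if $\pi$ is not a discrete series, and $\mc Q(\phi)\ge c\operatorname{dist}(\phi,\C\psi)^2$ if it is.

\underline{Growth of $\mc I$:} We have $\sum L(X_i)^2\psi=-b\psi$. Let $\chi$ be real, Lipschitz, bi-$K$-invariant and compactly supported. Integration by parts gives
\begin{equation}\label{ims}
\mc Q(\chi\psi)=\sum_i\|(L(X_i)\chi)\psi\|^2.
\end{equation}
For $\chi_s=\max(0,\min(1,s+1-\varrho))$, this is at most $\mc I(s+1)-\mc I(s)$. If $\pi$ is not a discrete series, we get $\mc I(s+1)\ge(1+c)\mc I(s)$.

Otherwise $\mc I(\infty)=1/\deg\pi\asymp D(\lb)^{-1}$. The function $\phi=(1-\chi_s)\psi$ has the same distance from $\C\psi$ as $\chi_s\psi$, and it is supported where $\varrho\ge s$. By Cauchy--Schwarz and \eqref{localmass}, the square of this distance is at least
\[
\|\phi\|^2\,\mc I(s)/\mc I(\infty)\gg\mc I(\infty)-\mc I(s+1).
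\]
So $1-\mc I(s)/\mc I(\infty)$ decays exponentially. In both cases,
\[
\mc I(s)^{-1}\le\deg\pi+O(e^{-cs}D(\lb)).
\]

\underline{The function:} Put $\chi=\chi_s^{d+1}$ and $f_0=\chi\bar\psi/\int\chi|\psi|^2$. Then $f_0^*=f_0$, and $f_0$ transforms under $L(K)$ as $v$ does. Since $\tau$ occurs once, $\pi(f_0)v$ is a multiple of $v$. Pairing with $v$ shows that it equals $v$. Also $f(1)=\|f_0\|^2\le\mc I(s)^{-1}$. This proves (1) and (2).

For (3), observe that $|\nabla\chi|^2\ll\chi_s^{2d}\le\|\lb\|\chi^2+\|\lb\|^{-d}$, and that the support of $\chi$ has volume $O(e^{Cs})$. Extend $\Lambda$ by zero on the root spaces. Using \eqref{rootbound} on $\mf k$, and \eqref{localmass} and \eqref{ims} on $\mf p$, we get
\[
\|L(X)f_0-\Lambda(X)f_0\|\ll e^{Cs}\|\lb\|^{1/2}|X|\|f_0\|\qquad(X\in\mf g_\R).
\]
Insert this in the identity $\langle L(g)L(X)f_0,f_0\rangle=-\langle L(g)f_0,L(\Ad(g)X)f_0\rangle$. Since $\Lambda$ takes imaginary values,
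\[
|\Lambda(X-\Ad(g)X)|\,|f(g)|\ll e^{Cs}\|\lb\|^{1/2}|X|f(1).
\]
Identify $-i\Lambda$ with a vector in $\mf g_\R$. For large $\|\lb\|$, its component in some simple ideal has norm $\gg\|\lb\|$, and we normalize this component to get $u$. For bounded $\|\lb\|$, (3) is trivial.
\end{proof}

\subsection{The Pre-Trace Inequality}

\begin{prop}\label{upper}
Let $\pi$ be an irreducible unitary representation of $G(\R)$ with regular integral infinitesimal character $\lb$. Let $h$ be a positive test function of size $Q$ and level $N$. Then
\[
\Tr(\pi,h)\ll Q^CD(\lb)\log^r(2N\|\lb\|).
\]
If $G$ is almost simple, then
\[
\Tr(\pi,h)\le h(1)\deg\pi+O\big(Q^CD(\lb)(N\|\lb\|)^{-c}\big).
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{arch} to a constituent of $\pi|_{G^0}$, which has the same formal degree as $\pi$. Extend $f$ by $\om^{-1}$ to $Z(\R)G^0$ and then by zero. Let
\[
V=\{\iota(v):\iota\in\Hom_{G(\R)}(\pi,L^2(\om)^{U_h})\}.
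\]
This space is finite-dimensional, and $R(f)$ is the identity on it. Choose an orthonormal eigenbasis $\phi_j$ for $R(h)$, with eigenvalues $a_j\ge0$. Then $\Tr(\pi,h)=\sum a_j$.

The operator $R(f\otimes h)$ is positive, preserves $V$, and has a continuous kernel. The kernel of its restriction to $V^\perp$ is therefore nonnegative on the diagonal. That is,
\[
\sum_ja_j|\phi_j(x)|^2\le\sum_{\gamma\in G(\Q)/Z(\Q)}(f\otimes h)(x^{-1}\gamma x).
\]
Integrate over $[G]_Y$ with $Y=(2QN\|\lb\|)^C$. By Lemma \ref{tight},
\[
\big(1-(2N\|\lb\|)^{-1}\big)\Tr(\pi,h)\le f(1)h(1)+J_Y(|f|,h).
\]
As $|f|\le f(1)\ll D(\lb)$, the first bound follows from Lemma \ref{offdiag} with $s=1$.

For almost simple $G$, take the geometric mean of parts (1) and (3) of that lemma. It gives $J_Y(|f|,h)\ll Q^Ce^{Cs}D(\lb)(N\|\lb\|)^{-c}$. Now choose $s=1+c'\log(N\|\lb\|)$ with $c'$ small.
\end{proof}

\section{Final Computation}
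\subsection{Weight and Level Aspects}
We first treat one fixed weight far from the walls.

\begin{lem}\label{godement}
Let $G$ be almost simple. There is $m_0$ such that, if $m(\lb)\ge m_0$ and $h$ has size $Q$ and level $N$, then $E_h(\lb)\ll_\lb Q^CN^{-c}$. If $h$ is principal, then $E_h(\lb)\ll_\lb Q^CN^{-c_\lv}\log^r(2N)$.
\end{lem}

\begin{proof}
Take $v$ and $V$ as in the last proof, with $\pi=\pi_\lb$. Put $f(g)=\deg\pi_\lb\cdot\langle v,\pi_\lb(g)v\rangle$. For any given $k$, we have $f(g)\ll_\lb\|\Ad g\|^{-k}$ once $m_0$ is large \cite{TV72}.

By Schur orthogonality, $R(f)$ is the orthogonal projection onto the vectors $\iota(v)$. So $R(f\otimes h)$ has finite rank, and we have Godement's formula
\[
\Tr(\pi_\lb,h)=\int_{[G]}\sum_\gamma(f\otimes h)(x^{-1}\gamma x)\,dx.
\]
The integrand equals $\sum_jR(h)\phi_j(x)\overline{\phi_j(x)}$ for an orthonormal basis of $V$. By Proposition \ref{upper}, $\|h\|_1\dim V\ll Q^C\Tr(\pi_\lb,e_h)\ll_\lb(QN)^C$. Lemma \ref{tight} then bounds the integral outside $[G]_Y$ by $O_\lb((QN)^CY^{-c})$.

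On $[G]_Y$, the term $\gamma=1$ gives $h(1)\deg\pi_\lb+O_\lb(Y^{-c})$. For the other terms, decompose $|f|$ dyadically in $\|\Ad g\|$ and apply Lemma \ref{offdiag}. The dyadic sum converges for large $k$. Finally, take $Y$ to be a large power of $2QN$ and use Lemma \ref{spectral}.
\end{proof}

\begin{thm}\label{mainresult}
There are $A,\delta>0$ such that the following bounds hold for every central character $\om$, every parameter $\lb$, and every test function $h$ of size $Q$ and level $N$.
\begin{enumerate}[(a)]
\item If $\lb$ is noncompactly regular, then
\[
\Err(\lb,h)\ll Q^A\,\eps(\lb)\log^r(2N)\le Q^A\,m(\lb)^{-c_\wt}\log^r(2N).
\]
\item If $G$ is almost simple, then for every $\lb$,
\[
\Err(\lb,h)\ll Q^A\,(N\|\lb\|)^{-\delta}.
\]
\item If $G$ is almost simple and $\lb$ is noncompactly regular, then
\[
\Err(\lb,h)\ll Q^A\,\eps(\lb)\,N^{-\delta}.
\]
For principal $h$, the factor $N^{-\delta}$ may be replaced by $N^{-c_\lv}\log^r(2N)$.
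\end{enumerate}
The constants depend only on $G$ and the lattice defining $\K$.
\end{thm}

\begin{proof}
\underline{Part (a):} Lemma \ref{spectral}, \eqref{domination} and Proposition \ref{upper} give the weak bound $E_h(\lb)\ll Q^C\log^r(2N)\|\lb\|^d$. Proposition \ref{extrapolate}(a) improves it to
\begin{equation}\label{euler}
E_h(\lb)\ll Q^C\log^r(2N)\,\eps(\lb)D(\lb)\qquad\text{for every }\lb.
\end{equation}
For noncompactly regular $\lb$, Lemma \ref{spectral} gives $\Err(\lb,h)=E_h(\lb)/\deg\pi_\lb$.

\underline{Part (b):} Write $\mc E$ for any quantity that is $O(Q^CD(\lb)(N\|\lb\|)^{-c})$. If $\pi$ has infinitesimal character $\lb$ and is not a discrete series, then Proposition \ref{upper} and \eqref{domination} give
\begin{equation}\label{nontempered}
\Tr(\pi,e_h)=\mc E,\qquad\Tr(\pi,h)=\mc E.
\end{equation}

The function $e_h$ has size $1$. So Proposition \ref{extrapolate}(b) and Lemma \ref{godement} give $E_{e_h}(\lb)\ll N^{-c}\eps(\lb)D(\lb)$ for every $\lb$. By Lemmas \ref{epsbound} and \ref{spectral} and by \eqref{nontempered},
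\[
\Tr(\pi_\lb,e_h)=\deg\pi_\lb+\mc E.
\]

By linearity we may assume $h=h^*$. Choose $b=(2Q)^C$ so that $be_h\pm h$ are positive. After division by $b+1$ they are test functions of size $Q$ and level $N$. Proposition \ref{upper} gives
\[
b\Tr(\pi_\lb,e_h)\pm\Tr(\pi_\lb,h)\le(b\pm h(1))\deg\pi_\lb+\mc E.
\]
Subtracting $b$ times the previous formula yields $\Tr(\pi_\lb,h)=h(1)\deg\pi_\lb+\mc E$.

\underline{Part (c):} Part (b), \eqref{nontempered} and Lemma \ref{spectral} give $E_h(\lb)\ll Q^CN^{-c}\|\lb\|^d$ for every $\lb$. Proposition \ref{extrapolate}(a) then proves the first bound. For principal $h$, the second bound follows from the first if $N\le(2Q)^C$, after increasing $A$. Otherwise it follows from Proposition \ref{extrapolate}(b) and Lemma \ref{godement}.
\end{proof}

\subsection{Classical Groups on the Walls}
By \eqref{euler}, only the nontempered terms prevent the sharp bound from holding for all $\lb$. For some groups we can bound them using Arthur's classification \cite{Art13}, completed by \cite{AGI24,HD26}.

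\begin{thm}\label{classical}
Let $G$ be the restriction of scalars of split $\Sp_{2n}$ or $\SO_{2n+1}$ from a totally real field $F$. Fix an open subgroup $U_0\subseteq\K$. For every parameter $\lb$ and every bi-$U_0$-invariant test function $h$ of size $Q$,
\[
\Err(\lb,h)\ll_{U_0}Q^A\,\eps(\lb).
\]
\end{thm}

\begin{proof}
Constants may depend on $U_0$. By \eqref{euler}, Lemma \ref{spectral} and $\|h\|_1\ll Q^C$, it suffices to show that
\begin{equation}\label{goal}
\sum_\Pi m_\disc(\Pi)\dim(\Pi^\infty)^{U_0}\ll\eps(\lb)D(\lb),
\end{equation}
where $\Pi_\infty$ has infinitesimal character $\lb$ and is not a discrete series.

By \cite[Thm.~1.5.2]{Art13}, the discrete spectrum is contained in the sum of the global packets of the parameters $\psi=\boxplus_i\tau_i[d_i]$. Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{n_i}(\A_F)$. At a real place, the infinitesimal character of $\tau_i$ is regular, and integral or half-integral. A generic unitary representation of this kind is tempered. The Archimedean packets are then Adams--Johnson packets \cite{AMR18}. They have bounded size, and they consist of discrete series if all $d_i=1$. So some $d_i>1$.

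At a finite place $v$, the Langlands parameter of any member of the packet has the same restriction to inertia as $\psi_v$. This restriction is a finite-to-one invariant of Bernstein components \cite[\S4.1]{Moe09}, \cite{Xu17}. Hence $\psi$ is unramified outside a fixed finite set, and at the remaining places its restriction to inertia has finitely many possibilities.

At such a place, the summand of $\psi_v$ of good parity has finitely many possibilities. So do the other summands, up to unramified twists. The packet is parabolically induced from these data, and unramified twists do not change the dimension of the fixed vectors in an induced representation. Thus each $\psi$ contributes $O(1)$ to \eqref{goal}.

Up to a quadratic twist of bounded conductor, $\tau_i$ is the transfer of a discrete automorphic representation of one of finitely many quasisplit classical groups $G_i$, of rank $\lfloor n_i/2\rfloor$. This representation has bounded level, by the same finiteness. It is a discrete series at infinity, with parameter $\lb_i$ say. It is therefore cuspidal \cite{Wal84}, and it contributes to the cohomology of a fixed locally symmetric space with a local system of rank $\asymp D^{G_i}(\lb_i)$ \cite{Bor81}. That space has the homotopy type of a finite complex. So there are $O(D^{G_i}(\lb_i))$ choices for $\tau_i$.

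Given $\lb$, there are boundedly many possibilities for the data $(n_i,d_i,\lb_i)$. At each real place, attach to a positive entry $x$ of the infinitesimal character of $\tau_i$ the coordinate $x+(d_i-1)/2$ of $\lb$. These coordinates are distinct. Some $d_i$ exceeds $1$, and for $\Sp_{2n}$ an even $d_i$ forces $n_i$ to be even. Hence $\sum n_i\le2n-1$, and at most $n-1$ coordinates are used.

Each factor $|x\pm x'|$ or $x$ of $D^{G_i}(\lb_i)$ is bounded by a constant times the corresponding factor of $D(\lb)$. Thus $\prod_iD^{G_i}(\lb_i)\ll D_\Psi(\lb)$, where $\Psi$ is conjugate to the root system of the Levi subgroup $\GL_1\times\Sp_{2n-2}$ or $\GL_1\times\SO_{2n-1}$. Since $\Psi\in\mc S$, this proves \eqref{goal}.
\end{proof}

\subsection{Optimality}

\begin{prop}\label{optimal}
In each irreducible Dynkin type there are an almost simple $G$ with $G_\ad(\R)$ noncompact, a fixed test function $h$, and a sequence of parameters with $m(\lb)\to\infty$ along which
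\[
|\Err(\lb,h)|\gg m(\lb)^{-c_\wt}.
\]
\end{prop}

\begin{proof}
\underline{Types other than $C_n$ with $n\ge3$:} Twisting a Chevalley basis gives any simple adjoint real group with discrete series a $\Q$-form $G$ in which $T$ is rational and split by $\Q(\sqrt{-3})$, with Galois acting on characters by $-1$. All points of $T$ of order $2$ or $3$ are then rational.

Choose $\gamma\in T(\Q)$ killed by all simple roots but one, so that its root system $\Psi$ is the one in \eqref{largest}, with $B_4$ in type $F_4$. We take $\gamma$ of order $2$ in types $B_n$, $E_8$, $F_4$, and of order $3$ otherwise.

Let $\gamma'\in G(\Q)$ be geometrically conjugate to $\gamma$. The center of $G^0_{\gamma'}$ is either finite or a one-dimensional torus with a rational point of order $3$. In both cases it is anisotropic, so $G_{\gamma'}^0$ lies in no proper rational Levi subgroup.

Let $h$ be the indicator function of $\gamma\K(N_0)$, and apply Theorem \ref{simple} to $\eta_\lb\otimes h$. The contributing classes form a finite set, which shrinks as $N_0$ becomes more divisible. Semisimple orbits are closed. So for suitable $N_0$, every remaining class is geometrically conjugate to $\gamma$, and those with $M=G$ are conjugate to $\gamma$ over every $\Q_p$. We may also assume $h(1)=0$.

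By the product formula for Kottwitz signs \cite{Kot83}, the remaining coefficients $a(G,\gamma')$ all have the same sign. For $M\ne G$, the group $M_{\gamma'}^0$ has fewer roots than $\Psi$. Hence
\[
I(\eta_\lb\otimes h)=b\tr\xi(\gamma^{-1})+O(\|\lb\|^{|\Psi^+|-1}),\qquad b\ne0.
\]

In \eqref{weyl}, the terms with the same frequency as $w=1$ come from the $w$ that fix $\gamma$ and preserve $\Psi^+$. For these,
\[
\sgn(w)\gamma^{w\rho-\rho}=\prod_{\alpha\in\Phi^+\setminus\Psi}\frac{1-\gamma^{-\alpha}}{1-\gamma^{-w\alpha}}=1,
\]
so they do not cancel. Thus on some residue class, $\tr\xi(\gamma^{-1})$ is a polynomial of degree exactly $|\Psi^+|$. Along a generic ray in this class, the average of $\Err$ over the $L$-packet has absolute value $\gg m(\lb)^{-c_\wt}$. The same then holds for some member of the packet.

\underline{Type $C_n$ with $n\ge3$:} Here the extremal term is endoscopic. Take $G=\Res_{F/\Q}\Sp_{2n}$, where $F=\Q$ for even $n$ and $F=\Q(\sqrt3)$ for odd $n$. Take $\om=1$, and let $h$ be the indicator function of $\K=\Sp_{2n}(\widehat{\mc O}_F)$.

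In the proof of Proposition \ref{structure}, the terms of largest possible degree $[F:\Q](n^2-n)$ are the central terms of the quasisplit endoscopic groups $H=\SO_{2n}^\zeta$. By the fundamental lemma, the quadratic character $\zeta$ must be unramified at all finite places. For $H$ to have discrete series, $\zeta$ must equal $\sgn^n$ at all real places. For our choice of $F$ there is exactly one such $\zeta$, and then $h^H(1)\ne0$.

At a real place, the stable orbital integrals of $\varphi_\lb^H$ on the compact torus have Weyl numerator $\pm\sum_w\kappa(w)\sgn(w)e^{-w\lb}$, where $\kappa(w)$ is the parity of the number of sign changes in $w$ \cite[\S7]{Kot90}. So $\varphi_\lb^H$ is a fixed nonzero multiple of $\pm(\eta^H_\lb+\eta^H_{s\lb})$, where $s$ is the reflection in a long root. Replacing $\lb$ by $s\lb$ reverses the sign.

Making this replacement at one place gives
\[
\Tr(\pi_\lb,h)-\Tr(\pi_{s\lb},h)=b\,D_\Psi(\lb)+O(\|\lb\|^{|\Psi^+|-1}),\qquad b\ne0,
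\]
where $\Psi$ is the root system of $H$. The two main terms are equal, so along a regular ray one of the two errors is as large as claimed.
\end{proof}

\section{Corollaries}
Let $G$ be almost simple. Let $\mc F_k=\mc F(\om_k,\lb_k,U_k)$ be any sequence of families, with levels $N_k$, such that $N_k\|\lb_k\|\to\infty$. The weights may lie on walls, and the groups $U_k$ need not be nested.

\subsection{Plancherel Equidistribution}
\begin{cor}
Suppose that $S$ and the $S$-component $\om_S$ of $\om_k$ are fixed. For every $h_S\in C_c^\infty(G(\Q_S),\om_S^{-1})$,
\[
\mu_{\mc F_k}(\widehat h_S)=\mu^{\rm pl}_\om(\widehat h_S)+O_{h_S}\big((N_k\|\lb_k\|)^{-\delta}\big).
\]
\end{cor}
\begin{proof}
Rescale $h_S$ and apply Theorem \ref{mainresult}(b).
\end{proof}

\subsection{Sato-Tate Equidistribution}
For simplicity let $G$ be adjoint. Fix an element $\vartheta$ of the finite Galois group acting on $\widehat G$, and let $\mu^{\rm ST}_\vartheta$ be the Sato-Tate measure of \cite[\S5]{ST16}.

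\begin{cor}
Let $S=\{p_k\}$, where the primes $p_k\to\infty$ have Frobenius conjugate to $\vartheta$ and $\log p_k=o(\log(N_k\|\lb_k\|))$. Let $f$ be a linear combination of characters of ${}^LG$, restricted to $\widehat G\rtimes\vartheta$. Then the $a_{\mc F_k}$-weighted average of $f$ over the Satake parameters of the members of $\mc F_k$ unramified at $p_k$ tends to $\mu^{\rm ST}_\vartheta(f)$.
\end{cor}
\begin{proof}
The inverse Satake transform of $f$ has size and supremum norm $p_k^{O_f(1)}$ \cite[\S2]{ST16}. Apply Theorem \ref{mainresult}(b) to it and to the unit of the Hecke algebra. The average then differs by $o(1)$ from the integral of $f$ against the unramified Plancherel probability measure. That integral tends to $\mu^{\rm ST}_\vartheta(f)$ by \cite[Prop.~5.3]{ST16}.
\end{proof}

\end{document}
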